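\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\la}{{\mathsf a}}
\newcommand{\lb}{{\mathsf b}}

\title[Rank-stable commutative algebras]{Classification of rank-stable commutative algebras}
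\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely presented algebra is rank-stable if matrices which satisfy its relations up to small normalized rank are always close, in normalized rank, to matrices which satisfy them exactly. We determine all finitely generated commutative algebras with this property over an algebraically closed field of characteristic zero. Such an algebra is rank-stable if and only if each of its completed local rings at non-maximal primes is a quotient of a (possibly non-split) node. In particular, a reduced affine scheme is rank-stable exactly when it has dimension at most two and its surface components, taken together, have only nodes in codimension one.

The proof takes place in a category of matrices modulo matrices of small rank. For stability we tile approximate representations of a node by strings and bands. For instability we construct, over any function field, a simple approximate representation of a free algebra, and insert it into a wild local algebra.
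\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we decide for which systems of commutative polynomial equations every approximate matrix solution, in the sense of rank, is close to an exact one. Let $k$ be an algebraically closed field, and let
$$A=k\langle x_1,\dots,x_d\rangle/(r_1,\dots,r_l)$$
be a finitely presented associative algebra. It is called {\it rank-stable} if for each $\varepsilon>0$ there is $\delta>0$ with the following property. For any $n$ and any $X_1,\dots,X_d\in M_n(k)$ with $\rk r_j(X)\le\delta n$ for all $j,$ there are $X_1',\dots,X_d'\in M_n(k)$ such that
$$r_j(X')=0,\qquad \rk(X_i-X_i')\le\varepsilon n\qquad\text{for all }i,j.$$
When $A$ is commutative, the commutators are among the relations, so the matrices $X_i$ commute only approximately.

Approximation in the rank metric was studied for groups and algebras by Arzhantseva and P\u{a}unescu \cite{AP}. Rank-stability of algebras was investigated systematically by Bauer, Blachar and Greenfeld \cite{BBG}, who proved it for finite-dimensional algebras. The problem of finding all rank-stable commutative algebras contains the rank version of the classical question on almost commuting matrices. Elek and Grabowski \cite{EG} answered that question for complex matrices which are unitary or self-adjoint. Bachner \cite{Ba} proved that all linear sofic representations of a finitely generated amenable domain are conjugate. For a commutative domain, this deals with the approximate solutions concentrated at the generic point.

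The general answer depends on the singularities of $\Spec A$ along subvarieties of positive dimension.

\begin{defi}\label{def:subnodal}
Let $(R,\m)$ be a noetherian local ring containing a field of characteristic $\ne2,$ with residue field $F.$ We call $R$ subnodal if either $\dim_F\m/\m^2\le1,$ or $\dim_F\m/\m^2=2$ and the kernel of $\Sym^2(\m/\m^2)\to\m^2/\m^3$ contains a non-degenerate element.
\end{defi}

By the Cohen structure theorem and the formal Morse lemma, this means that $\widehat R$ is a quotient of $F[[u,v]]/(q)$ for a non-degenerate binary quadratic form $q$ over $F.$ Our main result is the following.

\begin{theo}\label{th:main}
Let $A$ be a non-zero finitely generated commutative algebra over an algebraically closed field $k$ of characteristic zero. The following are equivalent:

$\rm(i)$ $A$ is rank-stable;

$\rm(ii)$ for each non-maximal prime ideal $\p\subset A$ the local ring $A_\p$ is subnodal.

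\noindent The implication $\rm(ii)\Rightarrow(i)$ holds in every characteristic $\ne2.$
\end{theo}

\begin{cor}\label{cor:reduced}
Suppose in addition that $A$ is reduced. Then $A$ is rank-stable if and only if $\dim A\le2,$ and at the generic point of each curve in its singular locus the scheme $\Spec A$ has a node.
\end{cor}

For instance, the surfaces $xyz=0$ and $x^2=y^2z$ in affine $3$-space are rank-stable, while the surfaces $xy(x+y)=0$ and $x^2=y^3$ are not. Every reduced curve is rank-stable, but a non-reduced curve need not be. See Section \ref{sec:concluding} for further examples.

The dividing line in Theorem \ref{th:main} is the one between tame and wild commutative local rings, found by Drozd \cite{Dr} and extended to general residue fields by Klingler and Levy \cite{KL}. Wildness at a closed point does no harm. At any other point it destroys stability.

We treat a sequence of approximate solutions as an exact representation in a quotient category. This is the normalized rank analogue of Efimov's almost modules \cite{Ef}, which are representations modulo operators of finite rank, and we borrow his term. The proof of stability combines the filtrations of Gelfand--Ponomarev \cite{GP} and Ringel \cite{Ri} with the Rokhlin lemma. For finite-dimensional modules over string algebras, a decomposition into pieces of bounded size was obtained by Elek \cite{El}. In our situation the residue field itself acts only approximately and the node need not split over it, so no list of indecomposable modules is available. The proof of instability uses property (T) in the manner of Lubotzky and Zelmanov \cite{LZ}. Expanders play a similar role in Ioana's theorem \cite{Io} that $F_2\times\mathbb Z$ is not stable in permutations.

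Section \ref{sec:prelim} introduces almost modules and their primary decomposition. Section \ref{sec:fields} treats fields and smooth curves, and Section \ref{sec:node} treats nodes. We prove the implication (ii)$\Rightarrow$(i) in Section \ref{sec:stability}, and the converse in Section \ref{sec:construction}.

\section{Preliminaries on almost modules}
\label{sec:prelim}

Throughout, $k$ is algebraically closed of characteristic $\ne2,$ and $A\ne0$ is a finitely generated commutative $k$-algebra. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ and a sequence of positive integers $n_i\to\infty.$ The ultrapower $K=k^\omega$ is an algebraically closed field. We put $A_K=A\otimes_kK.$

We define a category $\cV.$ Its objects are sequences $V=(V_i)$ of finite-dimensional $k$-vector spaces such that
$$\dim V:=\lim_\omega\frac{\dim_kV_i}{n_i}<\infty.$$
Its morphisms are sequences of linear maps $f=(f_i),$ modulo those for which $\rk f:=\lim_\omega\rk(f_i)/n_i$ vanishes. This is a $K$-linear abelian category, with kernels and cokernels computed termwise. All short exact sequences in $\cV$ split. The function $\dim$ is additive and vanishes only on the zero object. Hence an endomorphism which is injective or surjective is invertible.

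The subobjects of $V$ carry the metric
$$d(U,U')=\dim(U+U')-\dim(U\cap U').$$
Sums, intersections, images and preimages are continuous in this metric.

\begin{lemma}\label{lem:diagonal}
1) An increasing (resp. decreasing) sequence of subobjects $U_m\subset V$ converges to a subobject which is its least upper (resp. greatest lower) bound. We denote it by $\bigcup U_m$ (resp. $\bigcap U_m$).

2) Consider finitely many equations of the form $\sum_jg_jfh_j=c$ for an unknown morphism $f.$ If they can be solved up to errors of arbitrarily small rank, then they can be solved exactly.
\end{lemma}

\begin{proof}
Suppose that we have a countable list of conditions, and for each $m$ a sequence $(\xi_i^{(m)})_i$ which satisfies the first $m$ of them for $\omega$-almost all $i.$ Put $\xi_i=\xi_i^{(m)},$ where $m\le i$ is the largest number such that $\xi_i^{(m)}$ satisfies the first $m$ conditions. Then $(\xi_i)$ satisfies each condition for almost all $i.$

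For 2), apply this to the conditions that the errors have rank $\le n_i/l,$ $l\ge1.$ For an increasing sequence in 1), apply it to the conditions
$$\dim_k(U_{m,i}+U_i)\le\dim_kU_i+n_i/l,\qquad \dim_kU_i\le(\sup_m\dim U_m+1/l)n_i.$$
We get $U\supset U_m$ with $\dim U=\sup\dim U_m,$ and this forces $U$ to be the least upper bound. The decreasing case is dual.
\end{proof}

Let $B$ be a $K$-algebra. An {\it almost $B$-module} is an object $V\in\cV$ with a $K$-algebra homomorphism $B\to\End(V).$ Limits of monotone sequences of submodules are submodules. A sequence of finite-dimensional $A$-modules which defines an object of $\cV$ gives an almost $A_K$-module. Almost modules isomorphic to these are called {\it genuine}.

Let $\Sigma\subset B$ be a finite subset, and let $V',V$ be almost $B$-modules. A morphism $f:V'\to V$ in $\cV$ is a {\it $(\Sigma,\varepsilon)$-isomorphism} if
$$\dim\Ker f\le\varepsilon,\qquad\dim\Coker f\le\varepsilon,\qquad\rk(bf-fb)\le\varepsilon\quad\text{for }b\in\Sigma.$$
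We say that $V$ is a {\it limit} of a class of almost modules if for all $\Sigma$ and $\varepsilon>0$ there is such an $f$ with $V'$ in the class. A limit of limits is a limit, and limits are compatible with finite direct sums and with restriction of scalars. If $B$ is finitely generated, it suffices to test one generating set $\Sigma.$

\begin{prop}\label{prop:translation}
If $A$ is rank-stable, then every almost $A_K$-module is genuine. Conversely, if for all $(n_i)$ every almost $A_K$-module is a limit of genuine ones, then $A$ is rank-stable.
\end{prop}

\begin{proof}
Let $V\ne0$ be an almost module, and represent the generators of $A$ by operators on $V_i.$ The normalized ranks of the relators tend to zero along $\omega.$ If $A$ is rank-stable, so does the normalized distance to the nearest exact solution. Thus $V$ is genuine.

Suppose that $A$ is not rank-stable. Then there are $\varepsilon_0>0$ and tuples of $n_i\times n_i$ matrices whose relators have rank $\le n_i/i,$ with no exact solution within rank $\varepsilon_0n_i.$ Necessarily $n_i\ge i.$ These tuples define an almost module $V.$ Suppose that $f:V'\to V$ is a $(\{x_1,\dots,x_d\},\varepsilon)$-isomorphism, with $V'$ genuine. Finite-dimensional $A$-modules have full flags of submodules. So we can make $\dim_kV_i'$ equal to $n_i$ by passing to a submodule or by adding one-dimensional modules. We can then make $f_i$ bijective. For almost all $i$ both changes have rank $O(\varepsilon)n_i.$ Transporting the module structure along $f_i,$ we get an exact solution within rank $O(\varepsilon)n_i.$ This is impossible for small $\varepsilon.$
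\end{proof}

\begin{prop}\label{prop:primary}
Let $B$ be a commutative noetherian $K$-algebra. Every almost $B$-module is a limit of finite direct sums of almost modules over the rings $B_\fP/\fP^NB_\fP,$ where $\fP$ is prime and $N\ge1.$
\end{prop}

\begin{proof}
For $b\in B$ put $V^0(b)=\bigcup\Ker b^m$ and $V^1(b)=\bigcap\im b^m.$ Their dimensions add up to $\dim V.$ By continuity $b$ is surjective, hence invertible, on $V^1(b).$ It follows that $V=V^0(b)\oplus V^1(b).$ The elements $b$ with $\rk b^m\to0$ form an ideal $I(V).$ Call $V$ primary if every $b\notin I(V)$ acts invertibly. If moreover $V\ne0,$ then $I(V)$ is prime.

Every $V\ne0$ has a non-zero primary direct summand. Indeed, take a non-zero summand $V'$ with $I(V')$ maximal. For $b\notin I(V')$ the ideal of $V'^0(b)$ is strictly larger, so $V'^0(b)=0.$

Put $W_0=V$ and choose successively $W_{m-1}=V_m\oplus W_m.$ Here $V_m$ is primary, and its dimension is at least half of the supremum of the dimensions of primary summands of $W_{m-1}.$ The module $W=\bigcap W_m$ is a summand of each $W_m,$ with complement $\bigcup_l(V_{m+1}\oplus\dots\oplus V_l).$ Since $\dim V_m\to0,$ it has no non-zero primary summand. So $W=0,$ and $V$ is a limit of the modules $V_1\oplus\dots\oplus V_m.$

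Finally, let $V$ be primary, with $I(V)=\fP=(b_1,\dots,b_r).$ The submodules $\bigcap_j\Ker b_j^m$ converge to $V.$ Each is killed by a power of $\fP,$ and the elements outside $\fP$ act on it injectively, hence invertibly.
\end{proof}

The case of a maximal ideal is a variant of the result of \cite{BBG} on finite-dimensional algebras.

\begin{lemma}\label{lem:closed}
Let $\Lambda$ be a quotient of $A_K$ with $\dim_K\Lambda<\infty.$ Every almost $\Lambda$-module $V$ is genuine.
\end{lemma}

\begin{proof}
Since $A$ is finitely presented, finite-dimensional $A_K$-modules and their homomorphisms are represented by sequences of $A$-modules and their homomorphisms. So $N\otimes_KT$ is genuine for any such module $N$ and any $T\in\cV.$ Now $V$ is the cokernel of
$$\Lambda\otimes_K\Lambda\otimes_KV\to\Lambda\otimes_KV,\qquad\lambda\otimes\lambda'\otimes x\mapsto\lambda\lambda'\otimes x-\lambda\otimes\lambda'x,$$
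where $A_K$ acts on the first factor. This map is a finite sum of maps $\varphi\otimes g,$ with $\varphi$ an $A_K$-homomorphism and $g$ a morphism in $\cV.$ It is therefore represented by $A$-homomorphisms, and we can take termwise cokernels.
\end{proof}

\section{The case of fields and smooth curves}
\label{sec:fields}

Let $F$ be a finitely generated field extension of $K.$ The next lemma is a form of Bachner's monotiling \cite{Ba}. Its proof includes the standard argument on locally linearly dependent operators, see \cite{BS}.

\begin{lemma}\label{lem:tiling}
Let $X$ be an almost $F$-module, and $0\ne L\subset F$ a finite-dimensional $K$-subspace. There is a subobject $T\subset X$ in $\cV$ such that $L\otimes_KT\to X$ is an isomorphism.
\end{lemma}

\begin{proof}
Represent a basis $\ell_1,\dots,\ell_d$ of $L$ by operators $\ell_{j,i}$ on $X_i.$ Let $T_i\subset X_i$ be a maximal subspace such that $(\ell_{1,i},\dots,\ell_{d,i}):T_i^{d}\to X_i$ is injective, and let $Y_i$ be the image. By maximality, for every $x\in X_i$ the map
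$$\theta_x:k^d\to X_i/Y_i,\qquad c\mapsto\sum c_j\ell_{j,i}x$$
has a non-zero kernel. Choose $x$ with $\rk\theta_x$ maximal, and $0\ne c^{(i)}\in\Ker\theta_x.$ For every $x'$ we have $\theta_{x'}(c^{(i)})\in\im\theta_x,$ since otherwise $\theta_{x+\lambda x'}$ would have larger rank for general $\lambda\in k.$ So $\sum c_j^{(i)}\ell_{j,i}$ has rank $<d$ modulo $Y_i.$ These operators represent a non-zero element of $L,$ which is surjective on $X.$ Thus $Y=X.$
\end{proof}

For a finite subset $\Sigma\subset F,$ let $L_m$ be the span of the monomials of degree $\le m$ in $\Sigma.$ Its dimension is eventually polynomial in $m,$ so
\begin{equation}\label{eq:Folner}
\Sigma L_{m-1}\subset L_m,\qquad\dim_KL_{m-1}/\dim_KL_m\to1.
\end{equation}

\begin{cor}\label{cor:split}
Every short exact sequence of almost $F$-modules splits.
\end{cor}

\begin{proof}
Let $X\to X''$ be a surjection, and let $\Sigma$ generate the field $F$ over $K.$ Write $X''=L_m\otimes T$ and choose a lift $s_0:T\to X$ in $\cV.$ The section $\ell x\mapsto\ell s_0(x)$ commutes with $\Sigma$ on $L_{m-1}\otimes T.$ By \eqref{eq:Folner} and Lemma \ref{lem:diagonal} 2), some section commutes with $\Sigma,$ hence with $F.$
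\end{proof}

\begin{defi}
An almost $B$-module is elementary if it has the form $N\otimes_FX.$ Here $F$ is a finitely generated field over $K,$ $X$ is an almost $F$-module, and $N$ is a finite-dimensional $F$-vector space with a $K$-algebra homomorphism $B\to\End_F(N).$ A limit of finite direct sums of elementary modules is called hyperfinite.
\end{defi}

\begin{prop}\label{prop:hyperfinite}
A hyperfinite almost $A_K$-module is a limit of genuine ones.
\end{prop}

\begin{proof}
It suffices to consider $N\otimes_FX,$ with $N=F^r.$ Let $\Sigma$ be the set of matrix entries of the generators of $A.$ The algebra $K[\Sigma]$ is a finitely generated domain over an algebraically closed field. So there are homomorphisms $\beta_1,\dots,\beta_d:K[\Sigma]\to K$ which give an isomorphism $L_m\cong K^d.$ We obtain $X\cong L_m\otimes T\cong K^d\otimes T.$ On $L_{m-1}\otimes T$ this isomorphism intertwines each $b\in\Sigma$ with the diagonal matrix $(\beta_j(b)).$ Let $N_j=K^r,$ with $A_K$ acting through $\beta_j.$ By \eqref{eq:Folner}, $N\otimes_FX$ is a limit of the genuine modules $\bigoplus_jN_j\otimes_KT.$
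\end{proof}

We will use that an artinian local $K$-algebra has a coefficient field containing $K.$ This holds because $K$ is perfect.

\begin{prop}\label{prop:curves}
Let $Z$ be a field or a Dedekind domain, essentially of finite type over $K.$ Let $S$ be a finitely generated projective $Z$-module with a $K$-algebra homomorphism $B\to\End_Z(S).$ For every almost $Z$-module $H,$ the almost $B$-module $S\otimes_ZH$ is hyperfinite.
\end{prop}

\begin{proof}
We first show that $H$ is hyperfinite. By Proposition \ref{prop:primary} we may assume that $H$ is an almost module over $Z_\fP/\fP^NZ_\fP,$ which has the form $F[z]/(z^{l}).$ By Corollary \ref{cor:split} we can choose an $F$-linear complement $T_j$ to $\Ker z^{j-1}+z\Ker z^{j+1}$ in $\Ker z^j.$ The usual proof of the Jordan decomposition gives $H\cong\bigoplus_jF[z]/(z^j)\otimes_FT_j.$

The functor $S\otimes_Z-$ preserves elementary modules. It also preserves limits. Indeed, write $S=eZ^r$ with $e$ idempotent, and take a finite $\Sigma\subset B.$ Let $\Sigma'\subset Z$ contain the entries of $e$ and of the matrices of the elements of $\Sigma.$ If $f$ is a $(\Sigma',\varepsilon)$-isomorphism, then $ef^{\oplus r}e$ is a $(\Sigma,C\varepsilon)$-isomorphism, with $C$ depending only on $r.$
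\end{proof}

\section{The case of a node}
\label{sec:node}

This section is devoted to the following theorem.

\begin{theo}\label{th:node}
Let $F$ be a finitely generated field over $K,$ let $q$ be a non-degenerate binary quadratic form over $F,$ and put $\Lambda=F[u_1,u_2]/(q).$ Every almost $\Lambda$-module is hyperfinite.
\end{theo}

Let $E$ be the splitting field of $q,$ and let $G$ be the Galois group of $E/F.$ Then
$$\Lambda_E:=E\otimes_F\Lambda=E[u,v]/(uv).$$
Either $G$ is trivial, or $G=\{1,\tau\}$ and we may assume that $\tau$ interchanges $u$ and $v.$ Denote by $V$ the extension of scalars to $E$ of the given almost module. It carries a semilinear action of $G,$ and we need to show that $V^G$ is hyperfinite.

We work in the category of almost $E$-modules. By an element of an object we mean a morphism into it. All surjections split by Corollary \ref{cor:split}, so elements can be lifted just as for vector spaces.

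\subsection{Two filtrations}

We use the filtrations of \cite{GP, Ri}. Define two linear relations on $V$ by
$$x\to_\la y\iff y=ux,\qquad\qquad x\to_\lb y\iff x=vy.$$
For a word $w$ in the letters $\la,\lb,$ let $\to_w$ be the composite relation, read from left to right. For $U\subset V$ put
$$w(U)=\{x\mid x\to_wy\text{ for some }y\in U\},\qquad(U)w=\{y\mid x\to_wy\text{ for some }x\in U\}.$$
Define $P_w^-=w(0),$ $P_w^+=w(V),$ $Q_w^-=(0)w$ and $Q_w^+=(V)w.$ The inclusions $vV\subset\Ker u$ and $uV\subset\Ker v$ give
\begin{align*}
P_w^-&=P_{w\lb}^-\subset P_{w\lb}^+\subset P_{w\la}^-\subset P_{w\la}^+=P_w^+,\\
Q_w^-&=Q_{\la w}^-\subset Q_{\la w}^+\subset Q_{\lb w}^-\subset Q_{\lb w}^+=Q_w^+.
\end{align*}
We denote the two middle inclusions by $P_{w*}^-\subset P_{w*}^+$ and $Q_{*w}^-\subset Q_{*w}^+.$

A {\it right ray} is either a word in $\la,\lb$ which is infinite to the right, or a terminated word $w*.$ The right rays form a compact space, ordered lexicographically with $\lb<*<\la.$ An {\it interval} $I$ is either the set of rays which begin with a given finite word, or a single ray. We have defined $P_I^\pm,$ except when $I$ is an infinite ray. In that case we put $P_I^+=\bigcap P_w^+$ and $P_I^-=\bigcup P_w^-,$ where $w$ runs over the prefixes of the ray. Write $I'<I$ if $I'$ lies entirely below $I.$ Then $P_{I'}^+\subset P_I^-.$ Left rays, their intervals $J$ and the subobjects $Q_J^\pm$ are defined in the same way, reading from right to left, with $\la<*<\lb.$

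Let $\Omega$ be the space of pairs of a left ray and a right ray. For a {\it rectangle} $C=J\times I\subset\Omega$ put
$$V_C^+=Q_J^+\cap P_I^+,\qquad V_C^-=Q_J^-\cap P_I^++Q_J^+\cap P_I^-,\qquad\gr_C=V_C^+/V_C^-.$$
The number $\dim\gr_C$ is additive when an interval is divided into its three subintervals. Hence there is a Borel measure $\mu$ on $\Omega,$ of total mass $\dim V,$ with $\mu(C)=\dim\gr_C$ for clopen rectangles. By continuity this equality holds for all rectangles.

A {\it lift} of $C$ is a section $\gr_C\to V_C^+$ of the projection.

\begin{lemma}\label{lem:independent}
Choose lifts of finitely many pairwise disjoint rectangles. Then their sum $\bigoplus\gr_C\to V$ is injective.
\end{lemma}

\begin{proof}
We claim that the family contains $C=J\times I$ such that each other member $C'=J'\times I'$ satisfies $I'<I$ or $J'<J$ (compare \cite{GY}). Granting this, we have $V_{C'}^+\subset P_I^-+Q_J^-.$ Also $V_C^+\cap(P_I^-+Q_J^-)=V_C^-.$ So an element of the kernel has zero $C$-component, and we conclude by induction.

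Say that $C'$ covers $C$ if $I'$ meets $I$ and $J'>J.$ A member with the largest $\max J$ is not covered. Among the members which are not covered, choose $C$ with the largest $\min I.$ Suppose that some $C'\ne C$ satisfies neither $I'<I$ nor $J'<J,$ and choose it with the largest $\max J'.$ If $I'$ met $I,$ then $C'$ would cover $C.$ So $I'>I.$ By the choice of $C,$ some member $C''$ covers $C'.$ Then $C''\ne C,$ and $C''$ satisfies neither $I''<I$ nor $J''<J.$ This contradicts the choice of $C'.$
\end{proof}

Let $\sigma$ be the partial bijection of $\Omega$ which moves the first letter of the right ray, when it is not $*,$ to the left ray.

\begin{lemma}\label{lem:shift}
Let $c\in\{\la,\lb\}$ and $C=J\times cI,$ so that $\sigma C=Jc\times I.$ The relation $\to_c$ induces an isomorphism $\sigma:\gr_C\to\gr_{\sigma C}.$ For each lift $j$ of $C$ there is a lift $j'$ of $\sigma C$ with $j\to_cj'\sigma.$
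\end{lemma}

\begin{proof}
We have $P_{cI}^\pm=c(P_I^\pm)$ and $Q_{Jc}^\pm=(Q_J^\pm)c.$ So the object
$$R=\{(x,y)\in Q_J^+\oplus P_I^+\mid x\to_cy\}$$
surjects onto $V_C^+$ and onto $V_{\sigma C}^+.$ We show that the kernel of $R\to\gr_C$ is the sum of the subobjects $\{x\in Q_J^-\}$ and $\{y\in P_I^-\}$ of $R.$ It clearly contains both. Conversely, let $(x,y)\in R$ and $x=x'+x'',$ where $x'\in Q_J^-$ and $x''\in Q_J^+\cap c(P_I^-).$ Choose $y''\in P_I^-$ with $x''\to_cy''.$ Then $(x,y)=(x',y-y'')+(x'',y''),$ as required. By symmetry $R\to\gr_{\sigma C}$ has the same kernel. For the last assertion, lift $j$ to $R.$
\end{proof}

In particular, $\sigma$ preserves $\mu.$ If $G\ne1,$ then $x\to_\la y$ is equivalent to $\tau y\to_\lb\tau x.$ Let $\tau$ act on $\Omega$ by reversing words and interchanging $\la$ and $\lb.$ Then $\tau V_C^\pm=V_{\tau C}^\pm,$ so $\tau$ preserves $\mu.$ We have $\tau\sigma\tau=\sigma^{-1},$ both on $\Omega$ and on the objects $\gr_C.$

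\subsection{Strings and bands}

A {\it tower} is a sequence of rectangles $C,\sigma C,\dots,\sigma^{m-1}C,$ each step being as in Lemma \ref{lem:shift}. Let $\cT$ be either a tower or the orbit of a periodic point. We make
$$M(\cT)=\bigoplus_{D\in\cT}\gr_D$$
into an almost $\Lambda_E$-module. For a step $D\mapsto\sigma D$ with the letter $\la,$ let $u$ act by $\sigma:\gr_D\to\gr_{\sigma D}.$ For a step with the letter $\lb,$ let $v$ act by $\sigma^{-1}:\gr_{\sigma D}\to\gr_D.$ All other components of $u$ and $v$ are zero. Then
\begin{equation}\label{eq:model}
M(\cT)=S\otimes_{Z'}H,
\end{equation}
where $S$ is a $\Lambda_E\otimes_EZ'$-module which is free over $Z',$ with a basis $e_0,\dots,e_{m-1}.$ For a tower, $Z'=E$ and $H=\gr_C.$ For the orbit of a point $p$ of period $m,$ we take $Z'=E[s^{\pm1}]$ and $H=\gr_p,$ with $s$ acting by $\sigma^m.$ In this case we put $e_{i+m}=se_i.$

For a tower, Lemma \ref{lem:shift} gives lifts which satisfy the relation $\to_c$ at every step. Since $uv=0,$ the resulting map
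\begin{equation}\label{eq:tower}
M(\cT)\to V
\end{equation}
commutes with $u$ on all summands except the last, and with $v$ on all summands except the first. So both commutators have rank $\le\mu(C).$

\begin{lemma}\label{lem:finite_orbit}
Let $\cT\subset\Omega$ be a finite orbit of $\sigma.$ There is a homomorphism of almost $\Lambda_E$-modules $M(\cT)\to V$ whose restriction to each $\gr_p$ is a lift.
\end{lemma}

\begin{proof}
If $\cT$ is not periodic, it is a tower whose first point has left ray $*$ and whose last point has right ray $*.$ Since $Q_*^+=\Ker v$ and $P_*^+=\Ker u,$ the map \eqref{eq:tower} is a homomorphism.

Now let $p=(\cdots ww,\,ww\cdots)$ have period $m=|w|.$ The subobjects attached to its rays are
$$P^-=\bigcup w^N(0),\quad P^+=\bigcap w^N(V),\quad Q^-=\bigcup(0)w^N,\quad Q^+=\bigcap(V)w^N.$$
They satisfy $w(P^\pm)=P^\pm$ and $(Q^\pm)w=Q^\pm.$ Take any lift $j$ of $p.$ By Lemma \ref{lem:shift}, $j\to_wjs+\gamma$ for some $\gamma:H\to V_p^-.$ Given $\eta>0,$ for large $N$ we can write $\gamma=\alpha_0+\beta_0+e,$ where
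$$\alpha_0:H\to Q^+\cap w^N(0),\qquad\beta_0:H\to(0)w^N\cap P^+,\qquad\rk e\le\eta.$$
Choose chains
$$\alpha_0\to_w\alpha_1\to_w\dots\to_w\alpha_N=0,\qquad0=\beta_N\to_w\dots\to_w\beta_1\to_w\beta_0.$$
Each $\alpha_i$ takes values in $Q^+\cap P^-,$ and each $\beta_i$ in $Q^-\cap P^+.$ So
$$\tilde j=j+\sum_{i\ge0}\alpha_is^{-i-1}-\sum_{i\ge1}\beta_is^{i-1}$$
is again a lift. By linearity of $\to_w,$
$$\tilde j\ \to_w\ js+\alpha_0+\beta_0+e+\sum_{i\ge0}\alpha_{i+1}s^{-i-1}-\sum_{i\ge1}\beta_{i-1}s^{i-1}=\tilde js+e.$$
The intermediate terms of this relation give lifts of $\sigma p,\dots,\sigma^{m-1}p.$ Together with $\tilde j$ they define a map $M(\cT)\to V$ which commutes with $u$ and $v$ up to rank $\eta.$

The conditions of being a family of lifts and of commuting with $u,$ $v$ and with field generators of $E/K$ form a finite system of linear equations. Lemma \ref{lem:diagonal} 2) gives an exact solution.
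\end{proof}

\begin{lemma}\label{lem:descent}
Let $O\subset\Omega$ be a finite $G$-invariant union of $\sigma$-orbits, and let $M(O)$ be the direct sum of the corresponding modules. Then the almost $\Lambda$-module $M(O)^G$ is hyperfinite.
\end{lemma}

\begin{proof}
If $G=1,$ apply Proposition \ref{prop:curves} to \eqref{eq:model}. The same works for two orbits interchanged by $\tau,$ since $(M(\cT)\oplus M(\tau\cT))^G\cong M(\cT)$ over $\Lambda.$

Let $\tau\cT=\cT,$ and let $p\in\cT$ be the point with $H=\gr_p.$ Choose $l$ such that $\rho=\sigma^l\tau$ fixes $p.$ Let $\tau$ act on $Z'$ by the Galois action on $E$ and, in the periodic case, by $s\mapsto s^{-1}.$ Then $\rho$ is a semilinear involution of the $Z'$-module $H.$ The formula $\tau\sigma^i=\sigma^{-i-l}\rho$ shows that $\tau$ acts on \eqref{eq:model} as the tensor product of $\rho$ and the semilinear involution $e_i\mapsto e_{-i-l}$ of $S.$

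Put $Z=Z'^G.$ Since $E\otimes_FZ=Z',$ this is either $F$ or the coordinate ring of a smooth affine curve over $F.$ By Galois descent, $S^G$ is a finitely generated projective $Z$-module, and $M(\cT)^G=S^G\otimes_ZH^\rho.$ Proposition \ref{prop:curves} applies again.
\end{proof}

We recall the Rokhlin lemma of Ornstein and Weiss \cite{OW}. Let a countable amenable group $\Gamma$ act freely on a standard finite measure space, preserving the measure. Let $T\subset\Gamma$ be a finite set such that $\Gamma$ is a disjoint union of right translates of $T.$ Then for each $\eta>0$ there is a measurable set $Y$ such that the sets $tY,$ $t\in T,$ are disjoint and cover all but $\eta$ of the measure.

\begin{proof}[Proof of Theorem \ref{th:node}]
Let $\Omega_\infty\subset\Omega$ be the set of points with infinite $\sigma$-orbit. Consider the sets of points whose right ray is infinite and whose left ray is terminated of a given length. They are pairwise disjoint and have equal measures, so they are null. The same holds with the sides exchanged. Thus almost all points of $\Omega_\infty$ are non-periodic bi-infinite words.

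If $G\ne1,$ let $R_l$ be the set of such words fixed by $\sigma^l\tau.$ These sets are disjoint and $\sigma R_l=R_{l+2},$ so they are null too. Hence $\Gamma=\langle\sigma\rangle\rtimes G$ acts essentially freely on $\Omega_\infty.$

Fix $\eta>0$ and $m\ge1.$ There are countably many finite orbits. So we can choose $O$ as in Lemma \ref{lem:descent} with $\mu(\Omega\setminus(\Omega_\infty\cup O))<\eta.$ Lemma \ref{lem:finite_orbit} gives a homomorphism $M(O)\to V$ consisting of lifts. Averaging over $G,$ we make it equivariant.

Apply the Rokhlin lemma to $T=\{g\sigma^i\mid g\in G,\ 0\le i<m\}.$ By inner regularity we get a compact set $Y$ of non-periodic bi-infinite words whose translates $tY$ are disjoint and cover all but $\eta$ of $\Omega_\infty.$ For $r>m,$ let $C_1,\dots,C_N$ be those rectangles, given by two words of length $r$ in $\la,\lb,$ which meet $Y.$ By compactness, for large $r$ the rectangles $tC_j$ are pairwise disjoint and do not meet $O.$

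Let $\cT_j$ be the tower $C_j,\dots,\sigma^{m-1}C_j.$ The maps \eqref{eq:tower}, their $G$-conjugates and the map on $M(O)$ give an $E$-linear equivariant map
$$f:M=M(O)\oplus\bigoplus_{j}\bigoplus_{g\in G}M(g\cT_j)\to V.$$
It is injective by Lemma \ref{lem:independent}. Its cokernel has dimension $\le2\eta.$ Its commutators with $u$ and $v$ have rank at most $|G|\sum_j\mu(C_j)\le\dim V/m.$

Thus, for given finite $\Sigma\subset\Lambda$ and $\varepsilon>0,$ the map $f^G:M^G\to V^G$ is a $(\Sigma,\varepsilon)$-isomorphism when $\eta$ is small and $m$ is large. Its source is isomorphic to $M(O)^G\oplus\bigoplus_jM(\cT_j),$ which is hyperfinite. Hence so is $V^G.$
\end{proof}

\section{Stability of subnodal algebras}
\label{sec:stability}

\begin{lemma}\label{lem:base_change}
If $A$ satisfies condition $\rm(ii)$ of Theorem \ref{th:main}, then so does $A_K.$
\end{lemma}

\begin{proof}
Subnodal rings have dimension $\le1,$ so $\dim A\le2.$ Let $\fP\subset A_K$ be a non-maximal prime, and put $\p=\fP\cap A.$ The ring $A_K/\p A_K$ is a domain of the same dimension as $A/\p.$ In particular, $\p$ is not maximal.

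If $\fP=\p A_K,$ then by flatness the associated graded ring of $(A_K)_\fP$ is obtained from that of $A_\p$ by extension of the residue field. So $(A_K)_\fP$ is subnodal.

Otherwise $\dim A/\p=2,$ and there is a non-maximal prime $\q\supsetneq\p$ of $A.$ The completion of $A_\q$ is a quotient of a reduced one-dimensional local ring. Hence its localizations at non-maximal primes are fields. By faithful flatness $A_\p$ is a field. So $A$ is smooth over $k$ near $\p,$ and $(A_K)_\fP$ is regular of dimension one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}, $\rm(ii)\Rightarrow(i)$]
By Propositions \ref{prop:translation} and \ref{prop:primary}, it suffices to show that an almost module over $\Lambda=(A_K)_\fP/\fP^N(A_K)_\fP$ is a limit of genuine ones. If $\fP$ is maximal, this is Lemma \ref{lem:closed}. Otherwise choose a coefficient field $F\supset K$ in $\Lambda.$ By Lemma \ref{lem:base_change} and the Morse lemma, $\Lambda$ is a quotient of $F[u_1,u_2]/(q),$ with $q$ non-degenerate. It remains to apply Theorem \ref{th:node} and Proposition \ref{prop:hyperfinite}.
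\end{proof}

\section{Construction of non-genuine almost modules}
\label{sec:construction}

In this section $k$ has characteristic zero. For a subspace $U$ of a finite-dimensional vector space and an invertible operator $a,$ we put
$$\partial_a(U)=\dim_k(U+aU)-\dim_kU.$$
We use the distance $d(U,U')$ also for such subspaces, without normalization. Since $2\partial_a(U)=d(U,aU),$ we have $\partial_{ab}\le\partial_a+\partial_b.$

\subsection{Expansion with multiplicities}

For $\dim Y=1$ the next lemma is due to Lubotzky and Zelmanov \cite{LZ}. We need a constant which does not depend on $Y.$

\begin{lemma}\label{lem:expander}
There are constants $r_0,\kappa,$ and spaces $W$ of arbitrarily large finite dimension with operators $a_1,\dots,a_{r_0}\in GL(W),$ with the following property. For every finite-dimensional $Y$ and every subspace $U\subset W\otimes Y$ there is a subspace $Y_0\subset Y$ such that
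$$d(U,W\otimes Y_0)\le\kappa\,\partial(U),\qquad\text{where }\partial(U)=\sum_j\partial_{a_j\otimes1}(U).$$
\end{lemma}

\begin{proof}
Let $a_j$ be generators of $SL_3(\mathbb Z).$ Let $W$ be the space of functions with zero sum on $\mathbb P^2(\mathbb F_\ell),$ with $\ell$ prime, and put $N=\dim W.$ This representation is defined over $\mathbb Q.$ It is absolutely irreducible, because the action on $\mathbb P^2(\mathbb F_\ell)$ is doubly transitive. For fixed $\kappa,$ $\ell$ and $\dim Y$ the assertion is a first order statement about $k.$ So we may assume that $k=\mathbb C.$

By property (T) \cite{BHV}, there is $\kappa_0$ such that
$$\|\xi-\xi_0\|^2\le\kappa_0\sum_j\|a_j\xi-\xi\|^2$$
for each vector $\xi$ of each unitary representation of $SL_3(\mathbb Z),$ where $\xi_0$ is its projection to the invariants. Fix a Hermitian metric on $Y.$ We apply this to $\End(W\otimes Y)$ with the Hilbert--Schmidt norm, and to the orthogonal projection $\Pi$ onto $U.$ We have $\|a\Pi a^{-1}-\Pi\|^2\le2\partial_a(U)$ for unitary $a.$ By Schur's lemma we get
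\begin{equation}\label{eq:T}
\|\Pi-N^{-1}\otimes\Tr_W\Pi\|^2\le2\kappa_0\,\partial(U).
\end{equation}

Call $\alpha=\dim U/(N\dim Y)$ the slope of the pair $(Y,U).$ Call the pair semistable if no pair $(Y',U\cap(W\otimes Y'))$ with $0\ne Y'\subset Y$ has larger slope. By the Hilbert--Mumford criterion, this is semistability of $U$ for the action of $SL(Y)$ on the Grassmannian. By the Kempf--Ness theorem \cite{KN, MFK}, the orbit closure of a semistable point contains a zero of the moment map. In our case this is a subspace $U'$ whose projection satisfies $\Tr_W\Pi'=\alpha N.$ The function $\partial$ is invariant and lower semicontinuous, so $\partial(U')\le\partial(U).$ Applying \eqref{eq:T} to $U',$ we obtain for semistable pairs
\begin{equation}\label{eq:semistable}
\alpha(1-\alpha)N\dim Y\le2\kappa_0\,\partial(U).
\end{equation}

In general, take the Harder--Narasimhan filtration $Y^\bullet$ of the pair. Its graded pieces $(Y^j/Y^{j-1},U_j)$ are semistable, with decreasing slopes $\alpha_j.$ The $j$-th graded piece of $U+aU$ contains $U_j+aU_j,$ so $\sum_j\partial(U_j)\le\partial(U).$ Let $Y_0$ be the last $Y^j$ with $\alpha_j\ge1/2,$ or zero if there is none. By \eqref{eq:semistable},
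$$d(U,W\otimes Y_0)=\sum_jN\dim(Y^j/Y^{j-1})\min(\alpha_j,1-\alpha_j)\le4\kappa_0\,\partial(U).$$
\end{proof}

\begin{prop}\label{prop:simple}
Let $B$ be a finitely generated commutative domain over $k,$ of positive dimension. For a suitable sequence $(n_i)$ there is an almost module $X\ne0$ over the fraction field of $B_K,$ with endomorphisms $a_1,\dots,a_r,$ such that $0$ and $X$ are the only subobjects of $X$ in $\cV$ preserved by all the $a_j.$
\end{prop}

\begin{proof}
Let $L_i\subset B$ be the span of the monomials of degree $\le i$ in a fixed finite generating set, and put $d_i=\dim L_i.$ Then $d_i\to\infty$ and $d_{i-1}/d_i\to1.$ Choose $2d_i$ closed points of $\Spec B$ such that evaluation at any $d_i$ of them is an isomorphism $L_i\to k^{d_i}.$ This is possible, since we impose finitely many non-empty open conditions on an irreducible variety. Dividing the points into two halves, we get two coordinate systems on $L_i.$ Let $G_i$ and $G_i'$ be the groups of operators which are diagonal with entries $\pm1$ in these systems.

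Take $W_i$ from Lemma \ref{lem:expander}, of dimension $N_i\ge2^{d_i}.$ Put $X_i=W_i\otimes L_i$ and $n_i=N_id_i.$ A basis of $W_i$ identifies $X_i$ with $L_i^{N_i}.$ Let $c_i$ be a block diagonal operator with blocks in $G_i,$ in which each element of $G_i$ occurs at least $N_i/(2|G_i|)$ times. Define $c_i'$ in the same way from $G_i'.$ Our endomorphisms are $c,$ $c'$ and the operators $a_j\otimes1$ of Lemma \ref{lem:expander}.

Each coordinate system gives a diagonal action of $B$ on $L_i.$ For $b\in L_e,$ both actions agree on $L_{i-e}$ with multiplication by $b.$ So they define the same action of $B_K$ on $X,$ and this action commutes with all our endomorphisms. A non-zero element of $B_K$ is represented by non-zero elements of a fixed $L_e.$ They are injective on $L_{i-e},$ so the element is invertible on $X.$

Let $U\subset X$ be an invariant subobject. All estimates below are along $\omega.$ By Lemma \ref{lem:expander} we may assume that $U_i=W_i\otimes Y_i.$ Invariance under $c$ implies that the average of $\partial_g(Y_i)$ over $g\in G_i$ is $o(d_i).$ By subadditivity, the maximum is at most twice the average.

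Choose a coordinate subspace $D_i$ of the first system onto which $Y_i$ projects isomorphically. Let $g\in G_i$ have the fixed space $D_i.$ Then $D_i\subset Y_i+gY_i,$ so $d(Y_i,D_i)=o(d_i).$ Similarly $d(Y_i,D_i')=o(d_i)$ for a coordinate subspace $D_i'$ of the second system, of the same dimension $y_i=\dim Y_i.$ By the choice of the points, $\dim(D_i\cap D_i')=\max(0,2y_i-d_i).$ Therefore $\min(y_i,d_i-y_i)=o(d_i),$ that is, $U=0$ or $U=X.$
\end{proof}

It follows that an endomorphism of $X$ in $\cV$ which commutes with all the $a_j$ is zero or invertible.

\subsection{The two minimal wild algebras}

The two algebras in the next lemma are wild by \cite{Dr}. We need to control endomorphisms in the category $\cV,$ so we give explicit constructions.

\begin{lemma}\label{lem:wild}
Let $\Lambda_0$ be one of the algebras
$$k[x,y,z]/(x,y,z)^2,\qquad k[u,v]/(u^2,uv^2,v^3).$$
Let $B$ and $(n_i)$ be as in Proposition \ref{prop:simple}, and let $F'$ be the fraction field of $B_K.$ There are an almost $F'\otimes_k\Lambda_0$-module $V\ne0$ and a number $M$ such that every endomorphism $\gamma$ of $V$ commuting with $\Lambda_0$ is invertible or satisfies $\gamma^M=0.$
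\end{lemma}

\begin{proof}
We build $V$ from copies of $X$ and the maps $a_j,$ so that $F'$ acts automatically.

{\it The first algebra.} On $X'=X^{r+1}$ let $\alpha$ be a diagonal matrix with distinct entries from $k.$ Let $\beta$ be the matrix whose only non-zero entries are $\beta_{j,j+1}=1$ and $\beta_{j+1,j}=a_j.$ An endomorphism commuting with $\alpha$ and $\beta$ has the form $\varphi^{\oplus(r+1)},$ where $\varphi$ commutes with the $a_j.$ Put $V=X'\oplus X',$ and let $x,y,z$ act by $1,\alpha,\beta$ from the first summand to the second. Then $\gamma$ preserves $xV.$ It induces the same map $\varphi^{\oplus(r+1)}$ on $xV$ and on $V/xV.$ So $\gamma$ is invertible or $\gamma^2=0.$

{\it The second algebra: an auxiliary graded object.} Put $h=r+3,$ $X_0=X\oplus X$ and $X_1=\dots=X_h=X.$ Let $\iota_j:X_j\to X_0,$ for $1\le j\le h,$ be the maps
$$(1,0),\quad(0,1),\quad(1,1),\quad(1,a_1),\quad\dots,\quad(1,a_r).$$
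Consider the intervals of integers $I_0=[h+1,2h+1]$ and $I_j=[j,2h+1-j].$ Put
$$Y=\bigoplus_{n=1}^{2h+1}Y_n,\qquad Y_n=\bigoplus_{j:\,n\in I_j}X_j.$$
Let $T=T_0+T_1\in\End(Y)$ be defined as follows. The map $T_1:Y_n\to Y_{n+1}$ is the identity on $X_j$ if $n,n+1\in I_j,$ and is zero otherwise. The only non-zero components of $T_0$ are the maps $\iota_j:X_j\to X_0$ inside $Y_{h+1}.$

Let $g=g_0+g_{-1}+\cdots$ be an endomorphism of $Y$ with components of degrees $\le0.$ Suppose that $[T,g]$ has only components of negative degrees, that is,
\begin{equation}\label{eq:commutation}
[T_1,g_0]=0,\qquad[T_0,g_0]+[T_1,g_{-1}]=0.
\end{equation}
We claim that $g_0$ is invertible or $g_0^2=0.$

The first equation says that $g_0$ is an endomorphism of a sum of interval representations of a linearly oriented quiver. A non-zero morphism from the interval $[c,d]$ to $[c',d']$ requires $c'\le c\le d'\le d.$ So $g_0$ has diagonal blocks $\varphi_j\in\End(X_j),$ independent of $n,$ and its only other blocks go from $X_0$ to the $X_j$ with $j\ge1.$

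Fix $j\ge1.$ Take the block $X_j\to X_0$ of the second equation in degree $n,$ and sum over $n\in I_0\cap I_j.$ The commutator $[T_1,g_{-1}]$ contributes $\sum_n(\lambda_n-\lambda_{n+1}).$ Here $\lambda_n$ is the block of $g_{-1}$ from $X_j\subset Y_n$ to $X_0\subset Y_{n-1},$ and is zero if one of these summands is absent. This sum vanishes, so $\iota_j\varphi_j=\varphi_0\iota_j.$ By the choice of the $\iota_j,$ all the $\varphi_j$ with $j\ge1$ are equal to one map $\varphi$ commuting with $a_1,\dots,a_r,$ and $\varphi_0=\varphi\oplus\varphi.$ Since $\varphi$ is zero or invertible, the claim follows.

{\it The second algebra: the module.} Put
$$V_0=\bigoplus_nY_n\otimes\langle e_0,\dots,e_n\rangle,\qquad V_2=\bigoplus_nY_n\otimes\langle f_1,\dots,f_n\rangle.$$
For $y=\sum y_n\in Y$ write $ye_i=\sum_{n\ge i}y_n\otimes e_i,$ and similarly $yf_i.$ Define $\Phi,\Psi:V_0\to V_2$ by
$$\Phi(ye_0)=0,\qquad\Phi(ye_i)=yf_i\quad(i\ge1),\qquad\Psi(ye_i)=yf_{i+1}.$$
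Put $V_1=(V_0\oplus V_0)/R,$ where
$$R=\{(ye_1+(Ty)e_0,\,-ye_0)\mid y\in Y\}.$$
On $V=V_0\oplus V_1\oplus V_2$ define operators of degree one by
$$ux=[x,0],\qquad vx=[0,x],\qquad u[x,x']=\Phi x',\qquad v[x,x']=\Phi x+\Psi x'.$$
The last two expressions vanish on $R.$ We have $u^2=0,$ $uv=vu=\Phi$ and $v^2=\Psi,$ so $V$ is a $\Lambda_0$-module.

Since $\Phi$ is surjective, $(u,v)V=V_1\oplus V_2$ and $(u,v)^2V=V_2.$ So $\gamma$ induces maps $\gamma_i$ on the $V_i,$ and $\gamma_1,\gamma_2$ are induced by $\gamma_0$ on quotients of $V_0\oplus V_0$ and of $V_0.$ We have $\Ker\Phi=Ye_0$ and $\Phi\gamma_0(ye_{i+1})=\Psi\gamma_0(ye_i).$ By induction on $i$ there are $\psi_l\in\End(Y)$ such that
\begin{equation}\label{eq:gamma}
\gamma_0(ye_i)=\sum_{l=0}^i\psi_l(y)e_{i-l}.
\end{equation}
For $y\in Y_n$ we have $ye_{n+1}=0,$ so $\psi_0(y)e_{n+1}=0$ and $\psi_1(y)e_n=0.$ Thus $g=\psi_0$ has components of degrees $\le0,$ and $\psi_1$ has components of negative degrees. The fact that $\gamma_0\oplus\gamma_0$ preserves $R$ gives $[T,g]=\psi_1.$ So \eqref{eq:commutation} holds.

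By the claim, $g$ is invertible or nilpotent, of index bounded in terms of $h.$ By the triangular form \eqref{eq:gamma}, the same is true of $\gamma_0.$ It is then true of $\gamma_1,$ $\gamma_2$ and $\gamma.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}, $\rm(i)\Rightarrow(ii)$]
Suppose that $\p$ is a non-maximal prime such that $(A_\p,\m)$ is not subnodal. Put $B=A/\p,$ and let $F$ be its fraction field. Choose a coefficient field containing $k$ in $A_\p/\m^3.$

There is a surjection $A_\p\to F\otimes_k\Lambda_0,$ with $\Lambda_0$ as in Lemma \ref{lem:wild}, which induces the identity on the residue field. If $\dim\m/\m^2\ge3,$ take the first algebra. Otherwise $\dim\m/\m^2=2,$ and the kernel in Definition \ref{def:subnodal} consists of multiples of squares. A sum of two non-proportional such elements is non-degenerate. So the kernel is contained in $Fu^2$ for some $0\ne u\in\m/\m^2,$ and we take the second algebra.

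Lemma \ref{lem:wild} now gives an almost $A_K$-module $V.$ Its endomorphisms commute with $A_\p,$ hence with $\Lambda_0.$ So each of them is injective or has a kernel of dimension at least $\dim V/M.$

Suppose that $V$ is genuine, given by $A$-modules $V_i.$ Choose $t\in A$ whose image in $B$ is not constant. For each $\lambda\in K,$ the element $t-\lambda$ acts on $V$ as a non-zero element of $F'$ plus a commuting nilpotent operator, so it is invertible. Hence the largest dimension of an eigenspace of $t$ on $V_i$ is $o(n_i).$

Multiply together the linear factors of the characteristic polynomial of $t$ on $V_i,$ one at a time. The dimension of the kernel of the product grows from $0$ to $\dim_kV_i,$ in steps of size $o(n_i).$ So there are polynomials $g_i$ such that the endomorphism $(g_i(t))$ of $V$ has a kernel of dimension $\dim V/(2M).$ This is a contradiction. By Proposition \ref{prop:translation}, $A$ is not rank-stable.
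\end{proof}

\section{Examples and concluding remarks}
\label{sec:concluding}

Here $k$ has characteristic zero. A reduced complete subnodal ring is a field, a discrete valuation ring or a node. The completed local rings of a reduced finitely generated algebra are reduced. This gives Corollary \ref{cor:reduced}. Theorem \ref{th:main} also has the following formal consequences.

\begin{cor}
A non-zero quotient of a finitely generated rank-stable commutative algebra is rank-stable. Rank-stability can be checked on an \'etale cover of $\Spec A,$ and it depends only on the complement of any finite set of closed points.
\end{cor}

\begin{example}
All reduced affine curves, all normal affine surfaces and all their non-empty closed subschemes are rank-stable. No affine scheme of dimension at least three is rank-stable. A hypersurface $f(x,y,z)=0$ is rank-stable if and only if $f$ is squarefree and the surface has a node at the generic point of each curve of singularities. For the Whitney umbrella $x^2=y^2z$ this node is not split over the residue field $k(z).$
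\end{example}

\begin{example}
Let $\Lambda$ be a finite-dimensional local commutative algebra. Both $\Lambda$ and $k[t]$ are rank-stable. Their tensor product $\Lambda[t]$ is rank-stable if and only if $\Lambda$ is a quotient of $k[[u,v]]/(uv).$ Thus $k[t,u,v]/(u^2,v^2)$ is rank-stable, and $k[t,u,v]/(u^2,v^3)$ is not. The algebra $\Lambda[t_1,t_2]$ is rank-stable only for $\Lambda=k.$
\end{example}

We have not proved the implication (i)$\Rightarrow$(ii) in positive characteristic. In odd characteristic the only missing step is Lemma \ref{lem:expander}. Characteristic two is not treated at all. Finally, our proof of stability gives no explicit dependence of $\delta$ on $\varepsilon.$

\end{document}
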